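\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Kendall's conjecture and L\'evy-Khintchine type\\ representation of Markov groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A Markov semigroup is called a Markov group if its operators are invertible on the space of finite signed measures. We show that this property leaves very little room for randomness.
\begin{enumerate}
\item[(i)] On a countable state space, every Markov group has a bounded generator. This proves the Markov group conjecture of Kendall (1967). The same is true of every invertible positive $C_0$-semigroup on a Banach space with a $1$-unconditional basis. On $\ell^p$, $1\le p<\infty$, it is enough that one operator of the semigroup be bounded below.
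\item[(ii)] On a general state space, a Hunt process whose semigroup is a Markov group is piecewise deterministic. Its mean number of jumps in unit time is at most the cube of the norm of the inverse of the time-one operator.
\end{enumerate}
For Markov groups on open sets of $\mathbb{R}^n$ we deduce a L\'evy-Khintchine type representation with no diffusion part and a locally finite jumping measure.

\vskip 0.4cm\noindent{\it Keywords:} Markov group conjecture; Positive semigroup; Jumping measure; Piecewise deterministic Markov process; L\'evy-Khintchine type representation
\end{abstract}

\section{Introduction and main results}

Consider a L\'evy process on $\mathbb{R}^n$ with transition semigroup $(P_t)_{t\ge0}$ and L\'evy-Khintchine exponent
$$
\Psi(\xi)=-{\rm i}\,b\cdot\xi+\frac12\,\xi\cdot a\xi+\int_{\mathbb{R}^n}\left(1-e^{{\rm i}\xi\cdot x}+{\rm i}\,\xi\cdot x\,1_{\{|x|\le1\}}\right)\nu(dx).
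$$
Suppose that $\mu\mapsto\mu P_1$ is a bijection of the space of finite signed measures. Then $|e^{-\Psi}|$ is bounded away from zero, which forces $a=0$ and $\nu(\mathbb{R}^n)<\infty$. Conversely, a uniform motion interrupted by jumps at a finite rate has invertible transition operators. A Markov semigroup with this property is called a {\it Markov group}. The inverse operators are bounded, but as a rule they are not positive.

Without translation invariance, the description of Markov groups is an old problem even on a countable set $E$. Let $(p_{ij}(t))$ be a standard transition function on $E$, that is, a Markov $C_0$-semigroup on $\ell^1(E)$. If the rates $q_j=-p_{jj}'(0)\in[0,\infty]$ are bounded, then the generator is bounded and the semigroup extends to a group. The {\it Markov group conjecture} of Kendall \cite{Ke67} asserts the converse. It was studied in \cite{Sp67,Wi69,Cu75} and is one of the three problems in Kingman \cite{Ki83}. The strongest earlier result known to us is due to Gl\"uck \cite{Gl21}. He proved a universal a priori estimate for generators that are already known to be bounded, and deduced the conjecture for direct sums of finite chains. A general chain may explode or have instantaneous states, so that its generator is not described by its matrix of jump rates.

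Sun and Zhang \cite{SZ} analyzed Markov generators for which no formula is given in advance. Let $U\subset\mathbb{R}^n$ be open and let $m$ be a positive Radon measure on $U$ with full support. Write $(\cdot,\cdot)$ for the inner product of $L^2(U;m)$. Their hypothesis is the following.

\medskip
\noindent{\bf (D)} $(P_t)_{t\ge0}$ is a sub-Markovian $C_0$-semigroup of contractions on $L^2(U;m)$ whose generator $A$ and co-generator $\hat A$ satisfy $C_0^\infty(U)\subset D(A)\cap D(\hat A)$.
\medskip

\noindent Let $d$ be the diagonal, and let $U^\delta$ be the set of points of $U$ at distance more than $\delta$ from $\partial U$. By \cite[Theorem 1.2]{SZ}, condition (D) implies that for $\delta>0$ and $u,v\in C_0^\infty(U^\delta)$,
\begin{align}\label{SZ}
(-Au,v)={}&\frac12\sum_{i,j=1}^n\int_U\partial_iu\,\partial_jv\,d\nu_{ij}+\sum_{i=1}^n\int_{U^\delta}v\,\partial_iu\,d\nu_i^\delta+\int_Uuv\,dK\nonumber\\
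&+\int_{\{0<|x-y|\le\delta\}}(y-x)\cdot\big((v\nabla u)(y)-(v\nabla u)(x)\big)J(dxdy)\nonumber\\
&+2\int_{U\times U\setminus d}\big(u(y)-u(x)-(y-x)\cdot\nabla u(y)1_{\{|x-y|\le\delta\}}\big)v(y)J(dxdy).
\end{align}
Here $(\nu_{ij})$ is a symmetric nonnegative definite matrix of Radon measures on $U$, and the $\nu_i^\delta$ are signed Radon measures on $U^\delta$. The jumping measure $J$ and the killing measure $K$ are positive Radon measures on $U\times U\setminus d$ and $U$, respectively. Only the $\nu_i^\delta$ depend on $\delta$.

The idea behind (\ref{SZ}) is to work with the positive kernels that approximate the generator. These are split into a part near the diagonal and a part away from it. Positivity and the sub-Markovian property then give a uniform bound for their mass off the diagonal, weighted by $|x-y|^2$ (see \cite[Lemma 2.1]{SZ}). For Markov groups we prove a bound of a similar kind, in which invertibility allows the weight $|x-y|^2$ to be replaced by $1$.

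A drift moves all the mass off the diagonal and does no harm to invertibility. We therefore compare two independent copies of the process. For a semigroup of probability kernels on a standard Borel space $E$, put
$$
\rho_h(x):=\int_{E\times E\setminus d}P_h(x,dy)P_h(x,dz).
$$
Let $\mathcal{M}(E)$ be the space of finite signed measures on $E$ with the total variation norm, and let $\mathbb{D}:=\{2^{-l}:l=0,1,2,\dots\}$.

\begin{lem}\label{key}
Let $(P_t)$ be a semigroup of probability kernels on a standard Borel space $E$, defined at least for dyadic rational $t\ge0$, with $P_0=I$. Suppose that $\mu\mapsto\mu P_1$ is a bijection of $\mathcal{M}(E)$, and let $M$ be the norm of its inverse. Then, for $h=1/N\in\mathbb{D}$,
$$
\sum_{k=0}^{N-1}P_{kh}\rho_h(x)\le M^3,\qquad x\in E.
$$
\end{lem}

On a countable set, an estimate of this kind limits the time spent in states that are left quickly. There we can prove one in much greater generality. Call a real Banach space $\mathcal{X}$ of functions on a countable set $E$ a {\it sequence lattice} if the unit vectors $e_j$, $j\in E$, form a $1$-unconditional basis. It is ordered coordinatewise. Examples are $c_0$ and $\ell^p$, $1\le p<\infty$.

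\begin{thm}\label{T1}
Let $(T_t)_{t\ge0}$ be a positive $C_0$-semigroup on a sequence lattice $\mathcal{X}$. Suppose that one of the following conditions holds for some $t_0>0$.

\noindent(i) $T_{t_0}$ is bijective.

\noindent(ii) $\mathcal{X}=\ell^p(E)$ with $1\le p<\infty$, and $\inf_{\|x\|=1}\|T_{t_0}x\|>0$.

\noindent Then the generator of $(T_t)_{t\ge0}$ is bounded. In particular, the Markov group conjecture is true.
\end{thm}

No contractivity is assumed. For Markov chains we also obtain an explicit bound on the rates, which is polylogarithmic in the norm of the inverse (Corollary \ref{C1}). Surjectivity alone is not sufficient (Remark \ref{R1}).

On an uncountable space a Markov group can have an unbounded generator, as uniform motion shows. The next theorem says that deterministic motion is the only thing that can be added to a finite number of jumps. Let $X=(X_t,\mathbb{P}_x)$ be a normal, conservative Markov process on a Polish space $E$, with c\`adl\`ag paths and Borel transition kernels $P_t$. Assume that $X$ is strong Markov for its right continuous filtration, and that $\mathbb{P}_x(X_t\ne X_{t-})=0$ for all $x\in E$ and $t>0$. Denote by $\tau$ the infimum of the jump times of $X$.

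\begin{thm}\label{T2}
Suppose that $\mu\mapsto\mu P_1$ is a bijection of $\mathcal{M}(E)$, and let $M$ be the norm of its inverse. Then the following hold for every $x\in E$.

\noindent(i) The $\mathbb{P}_x$-expectation of the number of jumps of $X$ in $(0,1]$ is at most $M^3$.

\noindent(ii) There are $\zeta(x)\in(0,\infty]$ and a continuous curve $\varphi_t(x)$, $0\le t<\zeta(x)$, such that $\mathbb{P}_x$-a.s.
$$
0<\tau\le\zeta(x)\qquad\mbox{and}\qquad X_t=\varphi_t(x)\ \mbox{ for all }t<\tau.
$$
Moreover, $\varphi_{t+s}(x)=\varphi_s(\varphi_t(x))$ whenever $t+s<\zeta(x)$.
\end{thm}

By the strong Markov property, $X$ is thus piecewise deterministic. For such processes see \cite{Da84,JS96}. Adding a cemetery point preserves invertibility, since the extended operator is triangular. So the theorem covers Hunt processes with Borel kernels, and in particular all Feller semigroups that extend to groups. Our last result returns to the representation (\ref{SZ}).

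\begin{thm}\label{T3}
Suppose that (D) holds and that $P_1$ is bijective on $L^\infty(U;m)$. Then $\nu_{ij}=0$ for all $i,j$, and $J(U\times F\setminus d)<\infty$ for every compact $F\subset U$. There are signed Radon measures $b_1,\dots,b_n$ on $U$ such that for all $u,v\in C_0^\infty(U)$,
\begin{equation}\label{LK}
(-Au,v)=\sum_{i=1}^n\int_Uv\,\partial_iu\,db_i+2\int_{U\times U\setminus d}(u(y)-u(x))v(y)J(dxdy)+\int_Uuv\,dK.
\end{equation}
\end{thm}

Section 2 contains the proof of Theorem \ref{T1}. Lemma \ref{key} and Theorems \ref{T2} and \ref{T3} are proved in Section 3.

Besides the representation of \cite{SZ}, used for Theorem \ref{T3}, we borrow several classical ideas. Lemma \ref{lazy} is a localized form of the smoothing effect of laziness, familiar from zero-two laws \cite{OS70,FW73}. Case (i) of Theorem \ref{T1} uses Krivine's version of Grothendieck's inequality. Section 3 uses the coupling inequality (see \cite{Li92}). It also uses the principle that invertibility forces atoms in a representing kernel, which appears in Kalton \cite{Ka78}.

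\section{Markov groups on countable state spaces}

In this section $\mathcal{X}$ and $(T_t)_{t\ge0}$ are as in Theorem \ref{T1}. Rescaling time and multiplying $T_t$ by $e^{-\omega t}$ affect neither the hypotheses nor the conclusion. So we assume that $t_0=1$ and $\|T_t\|\le C_0e^{-t}$. Since $T_1=T_{1-t}T_t$, in both cases there is a constant $M$ with
\begin{equation}\label{low}
\|x\|\le M\|T_tx\|,\qquad x\in\mathcal{X},\ 0\le t\le1.
\end{equation}
Put $G_\lambda:=\int_0^\infty e^{-\lambda t}T_t\,dt$ for ${\rm Re}\,\lambda\ge0$, and $G:=G_0$. The complexification of $\mathcal{X}$ is normed by $\|x\|=\|\,|x|\,\|$.

The matrix of an operator $T$ is $T(z,j):=(Te_j)(z)$. A functional $\psi\in\mathcal{X}^*$ is identified with the function $j\mapsto\langle\psi,e_j\rangle$. For $F\subset E$, the symbol $1_F$ also denotes multiplication by the indicator of $F$.

The diagonal entries $p_j(t):=T_t(j,j)$ tend to $1$ as $t\to0$, and positivity gives $p_j(2t)\ge p_j(t)^2$. For $h\in\mathbb{D}$ define
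$$
S_h:=\{j\in E:p_j(h)\ge1/2\},\qquad B_h:=\{j\in E:1/2\le p_j(h)\le3/4\}.
$$
If $j\notin S_h$, let $h'$ be the largest element of $\mathbb{D}$ with $h'<h$ and $p_j(h')\ge1/2$. Then $p_j(h')^2\le p_j(2h')<1/2$, so $j\in B_{h'}$. Hence
\begin{equation}\label{cover}
E\setminus S_h\subset\bigcup_{h'\in\mathbb{D},\ h'<h}B_{h'}.
\end{equation}

\subsection{Decomposition of the transition matrix}

\begin{lem}\label{lazy}
Let $P$ be a substochastic matrix on $E$, and let $S\subset E$ satisfy $P(j,j)\ge1/2$ for $j\in S$. Let $\mu_0$ be a subprobability on $E$ and $\mu_k:=\mu_0P^k$. Then, for $N\ge1$,
$$
\sum_{k=0}^{N-1}\sum_{j\in S}|\mu_{k+1}(j)-\mu_k(j)|\le6\sqrt N.
$$
\end{lem}

\begin{proof}
After adding a cemetery outside $S$, we may assume that $P$ is stochastic and $\mu_0$ is a probability. Define a stochastic matrix $P'$ by $P'(j,\cdot)=2P(j,\cdot)-\delta_j$ for $j\in S$, and $P'(j,\cdot)=P(j,\cdot)$ for $j\notin S$. The $P$-chain can be run as follows. At a state in $S$ it tosses a fair coin, stays put on heads, and takes a $P'$-step on tails. At any other state it takes a $P'$-step.

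Let $Y_0,Y_1,\dots$ be the underlying $P'$-chain. Let $\sigma_l\in\{l-1,l,\dots,\infty\}$ be the index of its $l$-th visit to $S$. Let $\Gamma_l$ be the number of heads before the $l$-th tail in the sequence of coins. Then $\Gamma_l$ is independent of $Y$, and
$$
\beta_l(r):=\mathbb{P}(\Gamma_l=r)=\binom{l+r-1}{r}2^{-l-r},\qquad r\ge0.
$$
Put $\beta_l(r)=0$ for $r<0$. If $\sigma_l<\infty$, the $P$-chain tosses its $l$-th tail at time $\sigma_l+\Gamma_l$, in the state $Y_{\sigma_l}$. For $j\in S$, the probability of being at $j$ at time $k$ and then tossing a tail is $\mu_k(j)/2$. Therefore, for $j\in S$ and $0\le k\le N$,
$$
\mu_k(j)=2\sum_{l=1}^{N+1}\sum_{s\ge0}\mathbb{P}(\sigma_l=s,\,Y_s=j)\,\beta_l(k-s).
$$
It follows that the sum in the lemma is at most $2\sum_{l=1}^{N+1}\sum_{r\in\mathbb{Z}}|\beta_l(r+1)-\beta_l(r)|$.

The ratio $\beta_l(r+1)/\beta_l(r)=(l+r)/(2r+2)$ is nonincreasing in $r\ge0$, so $\beta_l$ is unimodal. The bound $\binom Lr2^{-L}\le(L+1)^{-1/2}$ gives $\max_r\beta_l(r)\le\frac12l^{-1/2}$. Hence the total variation of $\beta_l$ is at most $l^{-1/2}$. Finally, $2\sum_{l=1}^{N+1}l^{-1/2}\le4\sqrt{N+1}\le6\sqrt N$.
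\end{proof}

\begin{lem}\label{var}
Let $x\in\mathcal{X}$ have strictly positive coordinates and let $u:=Gx$. Then $T_tu\le u$ for $t\ge0$. For $h=1/N\in\mathbb{D}$, $s\ge0$ and $z\in E$,
\begin{equation}\label{smooth}
\sum_{k=0}^{N-1}\sum_{j\in S_h}\big|T_{s+(k+1)h}(z,j)-T_{s+kh}(z,j)\big|\,u(j)\le6\sqrt N\,u(z).
\end{equation}
\end{lem}

\begin{proof}
We have $T_tu=\int_t^\infty T_sx\,ds\le u$ and $u(j)\ge x(j)\int_0^\infty p_j(t)dt>0$. So the matrices $\tilde P_t(z,j):=T_t(z,j)u(j)/u(z)$ form a substochastic semigroup with diagonal entries $p_j(t)$. Apply Lemma \ref{lazy} with $P=\tilde P_h$, $S=S_h$ and $\mu_0=\tilde P_s(z,\cdot)$.
\end{proof}

\subsection{Estimate of the mass that leaves the diagonal}

A state in $B_h$ loses a fixed fraction of its mass in each step of length $h$. We use invertibility to show that such states are seldom occupied.

\begin{lem}\label{band}
There are constants $C<\infty$ and $\theta\in(0,1/2]$ such that
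$$
\|G1_{B_h}G\|\le Ch^\theta\qquad\mbox{and}\qquad\|G1_{E\setminus S_h}G\|\le Ch^\theta,\qquad h\in\mathbb{D}.
$$
\end{lem}

\begin{proof}
The second bound follows from the first by (\ref{cover}), positivity and summation of a geometric series. For the first, it suffices to test the positive operator $G1_{B_h}G$ on vectors $x$ with strictly positive coordinates, since these are dense in the positive cone. Fix such an $x$. Put $u=Gx$ and $N=1/h$, and let $F$ be a finite subset of $B_h$.

\medskip
\noindent{\it Case (i).} We use Krivine's theorem \cite[Theorem 1.f.14]{LT79}. It states that for every bounded operator $V$ on a Banach lattice and every finite family of vectors $y_a$,
\begin{equation}\label{Kr}
\Big\|\Big(\sum_a|Vy_a|^2\Big)^{1/2}\Big\|\le K_G\|V\|\,\Big\|\Big(\sum_a|y_a|^2\Big)^{1/2}\Big\|,
\end{equation}
where $K_G$ is Grothendieck's constant.

Let $0\le\phi\in\mathcal{X}^*$ and $\psi:=G^*\phi$. Since $GT_t\le G$, we have $T_t^*\psi\le\ps i$ replaced coordinatewise by the inequality
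$$
\sum_{j\in E}\psi(j)T_t(j,z)\le\psi(z),\qquad z\in E.
$$
For $a=(k,j)$ with $0\le k<N$ and $j\in F$, define $y_a\in\mathcal{X}$ and $\psi_a\in\mathcal{X}^*$ by
$$
y_a:=u(j)\,T_{kh}(I-T_h)e_j,\qquad\psi_a(z):=\psi(j)\,T_{1-kh}(j,z).
$$
As $T_{1-kh}T_1^{-1}T_{kh}=I$, we get
\begin{equation}\label{pair}
\langle\psi_a,T_1^{-1}y_a\rangle=\psi(j)u(j)(1-p_j(h))\ge\tfrac14\psi(j)u(j).
\end{equation}
Each $y_a(z)$ is a difference of two numbers in $[0,u(z)]$, so $|y_a|\le u$. By (\ref{smooth}), $\sum_a|y_a|\le6\sqrt Nu$. We also have $0\le\psi_a\le\psi$ and $\sum_a\psi_a\le N\psi$. Thus, coordinatewise,
$$
\Big(\sum_a|y_a|^2\Big)^{1/2}\le\sqrt6\,N^{1/4}u,\qquad\Big(\sum_a\psi_a^2\Big)^{1/2}\le N^{1/2}\psi.
$$
Sum (\ref{pair}) over $a$, apply the Cauchy-Schwarz inequality in each coordinate, and use (\ref{Kr}) with $V=T_1^{-1}$. This yields
$$
\frac N4\langle\psi,1_Fu\rangle\le N^{1/2}\Big\langle\psi,\Big(\sum_a|T_1^{-1}y_a|^2\Big)^{1/2}\Big\rangle\le\sqrt6\,K_GMN^{3/4}\|\psi\|\,\|u\|.
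$$
Letting $F\uparrow B_h$, we obtain
$$
\langle\phi,G1_{B_h}Gx\rangle\le10K_GM\|G\|^2h^{1/4}\|\phi\|\,\|x\|.
$$
So the lemma holds with $\theta=1/4$.

\medskip
\noindent{\it Case (ii).} Let $\varepsilon_j$, $j\in F$, be independent symmetric signs and $w:=\sum_{j\in F}\varepsilon_ju(j)e_j$. For $j\in F$,
$$
\mathbb{E}\big|((I-T_h)w)(j)\big|\ge\mathbb{E}\big[\varepsilon_j((I-T_h)w)(j)\big]=(1-p_j(h))u(j)\ge\tfrac14u(j).
$$
By Jensen's inequality, we can fix the signs so that $\|(I-T_h)w\|\ge\frac14\|1_Fu\|$. Put $y_k:=T_{kh}(I-T_h)w$ for $0\le k<N$. Then $|y_k|\le2u$, and $\sum_k|y_k|\le6\sqrt Nu$ by (\ref{smooth}). Together with (\ref{low}), this gives
$$
N\Big(\frac{\|1_Fu\|}{4M}\Big)^p\le\sum_{k=0}^{N-1}\sum_{z\in E}|y_k(z)|^p\le3\cdot2^p\sqrt N\,\|u\|^p.
$$
Hence $\|1_{B_h}Gx\|\le24Mh^{1/(2p)}\|Gx\|$, and the lemma holds with $\theta=1/(2p)$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

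\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
Let $\lambda=1+{\rm i}\xi$ with $|\xi|\ge\pi$. Choose $h=1/N\in\mathbb{D}$ with $\pi/2\le h|\xi|\le\pi$. Then ${\rm Re}\,e^{\lambda h}\le0$, so $|e^{\lambda h}-1|\ge1$. A change of variables shows that
$$
(e^{\lambda h}-1)G_\lambda=\int_0^\infty e^{-\lambda t}(T_{t+h}-T_t)dt+e^{\lambda h}\int_0^he^{-\lambda t}T_t\,dt.
$$
Let $x$ and $u=Gx$ be as in Lemma \ref{var}. For an integer $l\ge0$, integrating (\ref{smooth}) over $s\in[l,l+h]$ gives
$$
\int_l^{l+1}\sum_{j\in S_h}|T_{t+h}(z,j)-T_t(z,j)|\,u(j)\,dt\le6\sqrt h\,u(z).
$$
Consequently,
\begin{equation}\label{slow}
\sum_{j\in S_h}|G_\lambda(z,j)|\,u(j)\le\Big(6\sqrt h\sum_{l\ge0}e^{-l}+eh\Big)u(z)\le13\sqrt h\,u(z).
\end{equation}

Now let $x'$ be a complex vector with $|x'|\le x$, so that $|G_\lambda x'|\le u$. Write $G_\lambda^2=G_\lambda1_{S_h}G_\lambda+G_\lambda1_{E\setminus S_h}G_\lambda$. By (\ref{slow}),
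$$
|G_\lambda^2x'|\le13\sqrt h\,Gx+G1_{E\setminus S_h}Gx.
$$
Given $x'$, we can choose $x$ with $\|x\|$ arbitrarily close to $\|x'\|$. So Lemma \ref{band} provides a constant $C'$ such that
\begin{equation}\label{decay}
\|G_{1+{\rm i}\xi}^2\|\le C'|\xi|^{-\theta},\qquad|\xi|\ge\pi.
\end{equation}

Choose an integer $L$ with $L\theta>1$. By (\ref{decay}), the norm continuous function $\xi\mapsto G_{1+{\rm i}\xi}^{2L}$ is integrable in operator norm. In the strong sense, it is the Fourier transform of $t\mapsto1_{\{t>0\}}t^{2L-1}e^{-t}T_t/(2L-1)!$. Fourier inversion gives
$$
\frac{t^{2L-1}e^{-t}}{(2L-1)!}\,T_t=\frac1{2\pi}\int_{\mathbb{R}}e^{{\rm i}\xi t}G_{1+{\rm i}\xi}^{2L}\,d\xi,\qquad t>0.
$$
Hence $t\mapsto T_t$ is continuous in operator norm on $(0,\infty)$. By (\ref{low}),
$$
\|T_s-I\|\le M\|T_{1+s}-T_1\|\to0\qquad\mbox{as }s\downarrow0.
$$
The semigroup is uniformly continuous, so its generator is bounded.
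\end{proof}

Once the generator is known to be bounded, its size can be estimated by an argument of Landau-Kolmogorov type. We now drop the normalization $\|T_t\|\le C_0e^{-t}$.

\begin{cor}\label{C1}
Let $(P_t)_{t\ge0}$ be a standard sub-Markov transition function on a countable set $E$. Suppose that $t_0>0$ and $\|\mu\|_1\le M\|\mu P_{t_0}\|_1$ for all $\mu\in\ell^1(E)$. Then
$$
t_0\sup_{j\in E}q_j\le16e^4(2+\log M)^3.
$$
\end{cor}

\begin{proof}
Assume $t_0=1$ and put $T_t\mu=\mu P_t$. By Theorem \ref{T1}, the generator $Q$ is bounded. Let $q:=\sup_jq_j\le\|Q\|$, and suppose $q>0$. Then $B:=I+Q/q$ is a contraction of $\ell^1(E)$, and $T_t=\sum_{l\ge0}\pi_l(qt)B^l$ with $\pi_l(s)=e^{-s}s^l/l!$.

Fix an integer $k\ge2$. Differentiate the identity $\sum_l\pi_l(q+s)\pi_l(q+t)/\pi_l(q)=e^{st/q}$ at the origin, $k$ times in each variable. This gives $\sum_l\pi_l^{(k)}(q)^2/\pi_l(q)=k!\,q^{-k}$. By the Cauchy-Schwarz inequality,
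$$
\|Q^k\|\le M\|T_1Q^k\|\le Mq^k\sum_l|\pi_l^{(k)}(q)|\le M(kq)^{k/2}=:D.
$$
Let $f(t)=\langle\phi,T_t\mu\rangle$ with $\|\phi\|_\infty=\|\mu\|_1=1$. Then $|f|\le1$ and $|f^{(k)}|\le D$ on $[0,\infty)$. So the Taylor polynomial of $f$ at $0$ of degree $k-1$ is bounded by $2$ on $[0,c]$, where $c=(k!/D)^{1/k}$. Markov's inequality for polynomials gives $|f'(0)|\le4k^2/c\le4ekD^{1/k}$. Therefore
$$
q\le\|Q\|\le4ekM^{1/k}(kq)^{1/2},\qquad\mbox{that is,}\qquad q\le16e^2k^3M^{2/k}.
$$
Take $k=\max\{2,\lceil\log M\rceil\}$.
\end{proof}

\begin{rem}\label{R1}
(a) The Poisson process of rate $q$ on $\mathbb{Z}$ has $M=e^{2qt_0}$. So the exponent $3$ in Corollary \ref{C1} cannot be lowered below $1$. We do not know its best value.

(b) Surjectivity of $T_1$ on $\ell^1$ does not imply bounded rates. Start with one absorbing state. To each state $j$ already constructed, attach a new line of $N_j$ states that leads into $j$, each with rate $N_j/(1-\delta_j)$. Choose $\delta_j\in(0,1/2]$ with $\delta_jq_j\le1/20$. Then choose $N_j>q_j+1$ so large that the time needed to traverse the line lies in $[1-2\delta_j,1]$ with probability at least $9/10$. Repeat this for all new states, indefinitely.

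The resulting chain has unbounded rates, and from each state it is absorbed after finitely many jumps. If $j^*$ is the first state of the line attached to $j$, then $p_{j^*j}(1)\ge3/4$. The operator $W$ given by $We_j=e_{j^*}$ therefore satisfies $\|T_1W-I\|\le1/2$. Hence $T_1$ is surjective.
\end{rem}

\section{Markov groups on general state spaces}

\subsection{Estimate of the mass off the diagonal}

We work under the hypotheses of Lemma \ref{key}. All times in this subsection are dyadic rationals.

Let $H(w,\cdot)$ be the signed measure that $P_1$ maps to $\delta_w$. The ball $\{\|\mu\|\le M\}$, with the $\sigma$-field generated by the evaluation maps, is a standard Borel space. On it, $\mu\mapsto\mu P_1$ is a Borel injection. Its inverse is Borel by the Lusin-Souslin theorem \cite[\S15.A]{Kec95}, so $H$ is a signed kernel. We have $HP_1=I$, and injectivity gives $P_1H=I$. It follows that $H$ commutes with every $P_t$.

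\begin{lem}\label{sep}
Let $h=1/N\in\mathbb{D}$, and let $Y,Y'$ be independent Markov chains with kernel $P_h$ and arbitrary initial laws. Let $Z_h$ be the number of $k\in\{0,\dots,N-1\}$ with $Y_k=Y'_k$ and $Y_{k+1}\ne Y'_{k+1}$. Then $\mathbb{E}Z_h\le M$.
\end{lem}

\begin{proof}
Start the chains at distinct points $y$ and $z$. Letting them move together after their first meeting gives a coupling. Hence
$$
2=\|\delta_y-\delta_z\|\le M\|\delta_yP_1-\delta_zP_1\|\le2M\,\mathbb{P}_{y,z}(Y_k\ne Y_k'\mbox{ for }0\le k\le N).
$$
So after each separation, with conditional probability at least $1/M$, the chains stay apart for the next $N$ steps. By the strong Markov property, $\mathbb{P}(Z_h\ge l+1)\le(1-1/M)^l$ for $l\ge0$. Sum over $l$.
\end{proof}

Lemma \ref{sep} controls only what happens at atoms of the law of the chain. The next lemma uses the inverse kernel to remove this restriction.

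\begin{lem}\label{transfer}
Let $(t_k)$ be a countable family of times in $[0,1]$, and let $f_k\ge0$ be Borel functions. Suppose that for every probability measure $\mu$ on $E$,
\begin{equation}\label{atoms}
\sum_k\sum_{y\in E}f_k(y)\,\big(\mu P_{t_k}(\{y\})\big)^2\le c.
\end{equation}
Then $\sum_kP_{t_k}f_k(x)\le cM^2$ for every $x\in E$.
\end{lem}

\begin{proof}
Let $\mu_w$ be the total variation measure of $H(w,\cdot)$, so that $\mu_w(E)\le M$. The function $\kappa_t(w,y):=\mu_wP_t(\{y\})$ is Borel in $(w,y)$. Since $P_{1-t}HP_t=I$, we have for every $y\in E$
$$
1=\int_EP_{1-t}(y,dw)\,(HP_t)(w,\{y\})\le\int_EP_{1-t}(y,dw)\,\kappa_t(w,y).
$$
By Jensen's inequality, $\int_EP_{1-t}(y,dw)\kappa_t(w,y)^2\ge1$. Hence, for Borel $f\ge0$,
\begin{align*}
P_tf(x)&\le\int_EP_t(x,dy)\int_EP_{1-t}(y,dw)\,f(y)\kappa_t(w,y)^2\\
&\le\int_EP_1(x,dw)\sum_{z\in E}f(z)\kappa_t(w,z)^2.
\end{align*}
In the second step we bounded the term $z=y$ by the whole sum and used $P_tP_{1-t}=P_1$. The sum is Borel in $w$, being the integral of $f$ over the diagonal with respect to $\mu_wP_t\otimes\mu_wP_t$.

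The measure $P_1(x,dw)$ does not depend on $t$. So we may take $(t,f)=(t_k,f_k)$, sum over $k$ inside the integral, and apply (\ref{atoms}) to $\mu_w/\mu_w(E)$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{key}}]
Give both chains in Lemma \ref{sep} the initial law $\mu$. Then
$$
\sum_{k=0}^{N-1}\sum_{y\in E}\rho_h(y)\big(\mu P_{kh}(\{y\})\big)^2=\mathbb{E}Z_h\le M.
$$
Apply Lemma \ref{transfer} with $c=M$.
\end{proof}

For a Markov group on a countable set, $\rho_h(j)\ge3/8$ whenever $1/2\le p_{jj}(h)\le3/4$. By Lemma \ref{key}, the mean time spent in these states during $[0,1]$ is at most $\frac83M^3h$. This is the counterpart of Lemma \ref{band}, with $\theta=1$.

\subsection{Proof of Theorem \ref{T2}}

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
Let $X'$ be an independent copy of $X$, and put
$$
R_t(y):=\mathbb{P}_y\otimes\mathbb{P}_y\big(X_s\ne X_s'\mbox{ for some }s\in[0,t]\big).
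$$
Consider countably many intervals $[s_k,t_k]\subset[0,1]$ with dyadic endpoints and disjoint interiors. Start $X$ and $X'$ independently with law $\mu$. Let $Z$ be the number of $k$ such that the two paths agree at $s_k$ but differ somewhere in $[s_k,t_k]$. By right continuity, they then differ at a dyadic time in that interval. Hence $Z\le\liminf_{h\to0}Z_h$, where $Z_h$ is formed from the chains $(X_{kh})$ and $(X'_{kh})$. By Lemma \ref{sep} and Fatou's lemma,
$$
\sum_k\sum_{y\in E}R_{t_k-s_k}(y)\big(\mu P_{s_k}(\{y\})\big)^2=\mathbb{E}Z\le M.
$$
Lemma \ref{transfer} now gives
\begin{equation}\label{path}
\sum_k\mathbb{E}_x\big[R_{t_k-s_k}(X_{s_k})\big]\le M^3,\qquad x\in E.
\end{equation}

(i) There are no fixed times of discontinuity. So $X'$ is a.s. continuous at each of the countably many jump times of $X$, and therefore
$$
\mathbb{P}_y(X\mbox{ has a jump in }(0,h])\le R_h(y).
$$
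Apply (\ref{path}) to the intervals $[kh,(k+1)h]$, $0\le k<1/h$. The mean number of intervals $(kh,(k+1)h]$ that contain a jump is then at most $M^3$. Let $h\to0$ in $\mathbb{D}$ and use monotone convergence. In particular, $\tau>0$ a.s.

(ii) We first show that $X$ follows a deterministic path for a positive time. Put $s_k=2^{-k}$, $k\ge1$. If some path on $[0,s_k]$ has $\mathbb{P}_y$-probability greater than $1/2$, call it $g_k(y)$. Otherwise let $g_k(y)$ be the constant path at $y$. The map $g_k$ is Borel by the Lusin-Souslin theorem. The law of $X|_{[0,s_k]}$ under $\mathbb{P}_y$ gives mass at least $1-R_{s_k}(y)$ to some path. Considering separately the cases $R_{s_k}(y)<1/2$ and $R_{s_k}(y)\ge1/2$, we find
$$
\mathbb{P}_y\big(X|_{[0,s_k]}\ne g_k(y)\big)\le2R_{s_k}(y).
$$
Apply (\ref{path}) to the intervals $[s_k,2s_k]$. By the Borel-Cantelli lemma, $\mathbb{P}_x$-a.s. there is a $k_0\ge2$ such that $X$ follows $g_k(X_{s_k})$ on $[s_k,2s_k]$ for all $k\ge k_0$.

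Let $W^k$ be the path on $[s_k,1]$ that starts at $X_{s_k}$ and follows $g_k,g_{k-1},\dots,g_1$ in turn, each from the point reached so far. It is a Borel function of $X_{s_k}$. For $k\ge k_0$, it extends $W^{k-1}$ and agrees with $X$ on $[s_k,2s_{k_0}]$. So the $W^k$ converge a.s. to a right continuous path $W$ on $(0,1]$ that agrees with $X$ on $(0,2s_{k_0}]$. The limit is measurable with respect to the germ $\sigma$-field at time $0$. By Blumenthal's zero-one law, $W$ is $\mathbb{P}_x$-a.s. deterministic.

Let $\mathcal{G}$ be the Borel set of paths $\omega$ for which
$$
\mathbb{P}_{\omega(0)}\big(X=\omega\mbox{ on }[0,\varepsilon]\mbox{ for some }\varepsilon>0\big)=1.
$$
We have shown that $\mathbb{P}_y(\mathcal{G})=1$ for every $y$. Any two paths in $\mathcal{G}$ with the same starting point agree on an initial interval.

Next, start $X$ and $X'$ at $x$ and put $\sigma:=\inf\{t\ge0:X_t\ne X_t'\}$. When the path of $X'$ is held fixed, $\sigma$ is a stopping time for $X$. By the strong Markov property and Fubini's theorem, $X_{\sigma+\cdot}\in\mathcal{G}$ a.s. on $\{\sigma<\infty\}$. By symmetry, the same holds for $X'_{\sigma+\cdot}$.

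Let $\tau'$ be the first jump time of $X'$. On $\{\sigma<\tau\wedge\tau'\}$, continuity gives $X_\sigma=X'_\sigma$. The two paths would then agree beyond $\sigma$, contrary to the definition of $\sigma$. Thus a.s. $X=X'$ on $[0,\tau\wedge\tau')$.

Define $\zeta(x):=\sup\{t:\mathbb{P}_x(\tau>t)>0\}$. For $t<\zeta(x)$, two independent samples from $\mathbb{P}_x(\,\cdot\mid\tau>t)$ agree a.s. on $[0,t]$. So the conditional law of $X|_{[0,t]}$ is concentrated on a single continuous path. These paths are consistent in $t$ and define $\varphi_t(x)$. If $t+s<\zeta(x)$, the Markov property gives
$$
0<\mathbb{P}_x(\tau>t+s)=\mathbb{P}_x(\tau>t)\,\mathbb{P}_{\varphi_t(x)}(\tau>s).
$$
On $\{\tau>t+s\}$, the point $X_{t+s}$ is a.s. equal to both $\varphi_{t+s}(x)$ and $\varphi_s(\varphi_t(x))$. This proves the flow property.
\end{proof}

\begin{rem}
Two features of the countable case do not carry over.

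(a) A lower bound for $\|\mu P_1\|$ is no longer enough. Consider the process whose state is the whole past of a Brownian motion, together with its duration. The initial state can be read off from the state at time $1$. So $\mu\mapsto\mu P_1$ is an isometry, yet the process is not piecewise deterministic.

(b) The jump rate need not be bounded. On $\mathbb{R}\times\{0,1\}$, let the first coordinate $s$ move at unit speed, and let the second flip at rate $c(s)$, where $c\ge0$ is integrable and unbounded. Then $P_1$ is a translation combined with stochastic $2\times2$ matrices of determinant at least $e^{-2\|c\|_1}$. Hence it is invertible.
\end{rem}

\subsection{Proof of Theorem \ref{T3}}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
We first pass to kernels. The dual operators $\hat P_t$ extend to positive contractions of $L^1(U;m)$, and $\hat P_1$ is bijective there. Add an absorbing cemetery $\Delta$ of mass one that receives the lost mass. The extended $\hat P_1$ is still bijective.

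Every bounded operator on $L^1$ is a difference of positive operators. By disintegration, its adjoint is given a.e. by a bounded signed kernel, which gives no mass to a fixed null set from almost every point. Choose such kernels for $P_1^{-1}$ and for $P_t$, $t$ dyadic. The countably many identities between them hold outside a null set. Add to this set all points from which one of the kernels charges it, and repeat countably often. The complement is a Borel set $E\ni\Delta$ of full measure, on which the hypotheses of Lemma \ref{key} hold with some constant $M$.

For $h\in\mathbb{D}$, put $W_h:=\sum_{k\ge0}e^{-kh}P_{kh}\rho_h$. By Lemma \ref{key},
$$
0\le W_h\le M^3\sum_{l\ge0}e^{-l}\le2M^3.
$$
Also $W_h(\Delta)=0$ and $\rho_h=W_h-e^{-h}P_hW_h$. Let $0\le v\in C_0^\infty(U)$. The function $v-e^{-h}\hat P_hv$ is nonpositive outside the support of $v$, and its $L^2$-norm is at most $h\|(1-\hat A)v\|_2$. Therefore
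\begin{equation}\label{mass}
\int_U\rho_hv\,dm=\int_UW_h\,(v-e^{-h}\hat P_hv)\,dm\le c_vh,
\end{equation}
where $c_v:=2M^3\,m({\rm supp}\,v)^{1/2}\|(1-\hat A)v\|_2$.

Let $u\in C_0^\infty(U)$ and put $u(\Delta)=0$. For $y\in E$,
$$
P_h(u^2)(y)-(P_hu(y))^2=\frac12\int_{E\times E}(u(z)-u(z'))^2P_h(y,dz)P_h(y,dz')\le2\|u\|_\infty^2\rho_h(y).
$$
Multiply by $v/h$, integrate, and let $h\to0$. Since $u,u^2\in D(A)$, (\ref{mass}) gives
$$
(A(u^2)-2uAu,v)\le2c_v\|u\|_\infty^2.
$$
We evaluate the left side by (\ref{SZ}), with $\delta$ so small that $u,v\in C_0^\infty(U^\delta)$. The first order terms cancel, and we obtain
\begin{equation}\label{energy}
\sum_{i,j}\int_Uv\,\partial_iu\,\partial_ju\,d\nu_{ij}+2\int_{U\times U\setminus d}(u(y)-u(x))^2v(y)J(dxdy)+\int_Uu^2v\,dK\le2c_v\|u\|_\infty^2.
\end{equation}

Let $F'\subset U$ be a compact set containing the support of $v$. Choose $\chi\in C_0^\infty(U)$ with $0\le\chi\le1$ and $\chi=1$ near $F'$. Add the inequalities (\ref{energy}) for $u=\chi\cos(\xi\cdot x)$ and $u=\chi\sin(\xi\cdot x)$. For all $\xi\in\mathbb{R}^n$, this gives
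$$
\sum_{i,j}\xi_i\xi_j\int_Uv\,d\nu_{ij}+4\int_{F'\times U\setminus d}\big(1-\cos(\xi\cdot(x-y))\big)v(y)J(dxdy)\le4c_v.
$$
Both terms are nonnegative. A bounded quadratic form vanishes and $v$ is arbitrary, so $\nu_{ij}=0$. Now average over a centered Gaussian $\xi$ with covariance $sI$, let $s\to\infty$, and then let $F'\uparrow U$. By monotone convergence,
$$
\int_{U\times U\setminus d}v(y)J(dxdy)\le c_v.
$$
Hence $J(U\times F\setminus d)<\infty$ for every compact $F\subset U$.

The closed $\delta$-neighbourhood of a compact subset of $U^\delta$ is compact in $U$. So each term of (\ref{SZ}) that involves both $J$ and $\nabla u$ now converges absolutely on its own. Each is a sum of integrals of the functions $v\,\partial_iu$ against signed Radon measures on $U^\delta$. Combining these measures with $\nu_i^\delta$, we get (\ref{LK}) for $u,v\in C_0^\infty(U^\delta)$, with some measures $b_i^\delta$ on $U^\delta$.

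Finally, take $u(x)=x_i$ near the support of $v$. Then (\ref{LK}) expresses $\int v\,db_i^\delta$ in terms of $A$, $J$ and $K$ alone. So the measures $b_i^\delta$ are consistent as $\delta\downarrow0$, and they define the required measures $b_i$ on $U$.
\end{proof}

\end{document}
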